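# Homomorphisms from C\*-algebras: dense range, surjectivity, and the Albrecht–Dales conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a homomorphism from a C\*-algebra into a Banach algebra is continuous if it is surjective, or if it has dense range in a semisimple algebra. Assuming the continuum hypothesis, we characterize the C\*-algebras of cardinality at most $2^{\aleph_0}$ that admit a discontinuous homomorphism, and we construct a simple separable nuclear one. This disproves the Albrecht–Dales conjecture.

## 1. Introduction

Algebras are complex. A *homomorphism* is a linear multiplicative map, and a *representation* of a C\*-algebra is a \*-representation. Ideals are two-sided and need not be closed. CH denotes the continuum hypothesis.

### Previous results

Dales and Esterle proved under CH that every infinite-dimensional commutative C\*-algebra has a discontinuous homomorphism into a Banach algebra; see [Da]. To my knowledge, the following three noncommutative problems have remained open. For background see [Da, §5.4] and [Ve].

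1. **The dense range problem.** Is every homomorphism from a C\*-algebra with dense range in a semisimple Banach algebra continuous? This is known for surjections (Johnson) and for strongly semisimple targets (Rickart). It has been open even when the target is a C\*-algebra.

2. **The epimorphism problem.** Is every homomorphism from a C\*-algebra onto a Banach algebra continuous? This was proved for commutative domains by Esterle [E2], for commutative targets by Laursen (see [CR]), and for targets with commutative radical by Cho and Rho [CR]. Runde [Ru] proved continuity on the centre of the domain.

3. **The Albrecht–Dales conjecture.** Albrecht and Dales [AD] showed under CH that a C\*-algebra with infinitely many inequivalent irreducible representations of one finite dimension has a discontinuous homomorphism. They conjectured the converse. It is known for unital algebras without finite-dimensional representations (Sinclair [Si]), for AW\*-algebras [AD], and for AF algebras and certain other inductive limits (Ermert [Er]).

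### New results

**Theorem A.** Every homomorphism from a C\*-algebra with dense range in a semisimple Banach algebra is continuous.

**Theorem B.** Every homomorphism from a C\*-algebra onto a Banach algebra is continuous.

Let $\ell^\infty(A)$ be the C\*-algebra of bounded sequences in $A$. Call a finite-dimensional representation of it *standard* if it has the form $(x_l)\mapsto\lim_{\mathcal U}\sigma(x_l)$, for a representation $\sigma$ of $A$ and an ultrafilter $\mathcal U$ on $\mathbb N$, possibly principal.

**Theorem C.** Consider the following conditions on a C\*-algebra $A$.

- (a) Every homomorphism from $A$ into a Banach algebra is continuous.
- (b) If $I$ is an ideal, closed or not, and $A/I$ satisfies a polynomial identity, then $A/I$ is finite-dimensional.
- (c) Every finite-dimensional irreducible representation of $\ell^\infty(A)$ is standard.

Then (b)$\Leftrightarrow$(c)$\Rightarrow$(a). If CH holds and $|A|\le2^{\aleph_0}$, all three are equivalent.

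The cardinality restriction, which I do not remove, allows every C\*-algebra acting on a separable Hilbert space. Some set-theoretic hypothesis is needed for (a)$\Rightarrow$(b): by Solovay and Woodin, it is consistent that $C[0,1]$ satisfies (a) [DW].

**Theorem D.** There is an infinite-dimensional, simple, separable AH algebra with a nonzero commutative algebraic quotient. Under CH it has a discontinuous homomorphism into a commutative radical Banach algebra. In particular, the Albrecht–Dales conjecture is false.

**Corollary E.** Suppose that $A$ has real rank zero, or is separable with finite nuclear dimension. If $A$ has only finitely many inequivalent irreducible representations in each finite dimension, then it satisfies (a).

Theorems A and B and Corollary E are theorems of ZFC.

### Method and credit

The plan comes from the work of Albeverio, Ayupov and Kudaybergenov [AAK] on derivations of algebras of measurable operators. In their setting every pathology is the entrywise extension to matrices of a pathology of the centre. Infinitely many orthogonal equivalent abelian projections $p_n$ rule it out: one stores increasingly bad central elements in a single sum $\sum\lambda_np_n$ and recovers them by compression. Gliding humps of this kind go back to Bade and Curtis [BC].

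A general C\*-algebra has neither a useful centre nor abelian projections. Our main step, Theorem 3.2, produces a substitute for both modulo the continuity ideal. Section 5 then carries out the compression argument, and Section 6 the entrywise construction.

Robert and Rørdam [RR] discovered that a product of infinite-dimensional simple C\*-algebras can have a character. Ozawa used this to find a $c_0$-sum with no characters but with a nonzero commutative quotient [GT, §4]. Together with Esterle's theorem [E1], his example already leads to a non-simple counterexample to the conjecture, although I have not seen this noted. Section 6 generalizes his use of slowly decaying weights. Section 7 uses the Euler class method of Villadsen [Vi], as do [RR] and [ELN].

## 2. Preliminaries

Theorems A and B reduce to the unital case by adjoining identities. Conditions (a), (b) and (c) are also unchanged by unitization. For (c), note that $\ell^\infty(A)$ is an ideal of $\ell^\infty(\tilde A)$ with quotient $\ell^\infty$. So **in Sections 2–6, $A$ is a unital C\*-algebra.** Write $\operatorname{her}(a)=\overline{aAa}$.

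We use five standard facts. The first two hold in every C\*-algebra.

- **(F1)** If $x^*x\le b$, then $x=wb^{1/4}$ for some $w$ [Pe, 1.4.5].
- **(F2)** If $a,b,p\ge0$ and $a\le b+p$, then $a=uu^*+vv^*$ with $u^*u\le b$ and $v^*v\le p$ [Pe, 1.4.10].
- **(F3)** If $I$ is an ideal, $e\in\overline I$ and $eb=b$, then $b\in I$. Indeed, $b=(1-e+y)^{-1}yb$ for any $y\in I$ with $\|e-y\|<1$.
- **(F4)** If a closed ideal has infinite codimension, there is an infinite sequence of pairwise orthogonal positive elements outside it. To see this, lift a self-adjoint element with infinite spectrum from the quotient and use functional calculus.
- **(F5)** A unital homomorphism into a Banach algebra that vanishes on $I$ sends $\overline I$ to quasinilpotent elements. Indeed, for $y\in\overline I$ and $\lambda\in\mathbb C$, the element $1-\lambda(y-y')$ is invertible for some $y'\in I$.

Call an ideal $P$ a *root ideal* if it contains the square roots of its positive elements. By (F1), $x^*x\le b\in P$ then implies $x,x^*\in P$. Thus $P$ is self-adjoint and hereditary, and $x\in P$ if and only if $x^*x\in P$. A positive element lies in $P$ as soon as one of its positive powers does. We write $x\equiv y$ for $x-y\in P$.

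### The continuity ideal

Let $\theta$ be a homomorphism from $A$ into a Banach algebra. Its *separating space*
$$S=\{s:\ \theta(x_n)\to s\text{ for some sequence }x_n\to0\}$$
is a closed ideal of $\overline{\theta(A)}$. We use two classical results [Si, Lemmas 1.3 and 1.6]:

- For a bounded linear map $R$, the map $R\theta$ is continuous if and only if $RS=0$.
- (*Stability lemma.*) For any sequence $(r_n)$ in $A$, the spaces $\overline{\theta(r_1\cdots r_n)S}$ are eventually constant.

Define a unital homomorphism $\rho:A\to\mathcal B(S)$ by $\rho(a)s=\theta(a)s$. We call $P=\ker\rho$ the *continuity ideal*. The next lemma is essentially classical [Si].

**Lemma 2.1.**

1. For $a\ge0$, the space $\overline{\theta(a^t)S}$ is independent of $t>0$. In particular, $P$ is a root ideal.
2. If $a_1,a_2,\dots$ are pairwise orthogonal positive elements, then $\overline{a_nA}\subset P$ for all but finitely many $n$.
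3. If $\theta$ is discontinuous, then $P$ is not closed.

*Proof.* (1) The spaces $S_t=\overline{\theta(a^t)S}$ decrease, and $S_{s+t}=\overline{\theta(a^s)S_t}$. The stability lemma with $r_n=a^{\varepsilon2^{-n}}$ gives $S_u=S_v$ for some $0<u<v<\varepsilon$. Hence $S_t$ is constant for $t\ge u$. Since $\varepsilon$ is arbitrary, the claim follows.

(2) Otherwise there are pairwise orthogonal positive contractions $d_1,d_2,\dots$ outside $P$. Put $r_n=\sum_{j>n}2^{-j}d_j$. Then $d_nr_1\cdots r_n=0$, while $d_nr_1\cdots r_{n-1}$ is a nonzero multiple of $d_n^n$. The stability lemma gives $d_n^n\in P$ for large $n$, a contradiction.

(3) If $P$ is closed, it has finite codimension by (2) and (F4). By Cohen's factorization theorem, a null sequence in $P$ has the form $(ay_n)$ with $a\in P$ and $y_n\to0$. Since $\theta(a)S=0$, we have $\theta(ay_n)\to0$. So $\theta$ is continuous on $P$, and hence on $A$. ∎

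### Spectral blocks

Throughout, put
$$t_l=\exp(-l^4)\qquad(l\ge0).$$
For $l\ge1$ fix continuous functions $f_l,h_l:[0,1]\to[0,1]$ with
$$f_l=1\text{ on }[t_{l+1},t_l],\qquad h_lf_l=f_l,\qquad \operatorname{supp}h_l\subset(t_{l+2},t_{l-1}).$$

Let $P$ be any root ideal, and let $z\in\overline P\setminus P$ be positive with $\|z\|\le t_1$. Since $z\le\sum_l t_lf_l(z)$, the part of this sum indexed by some residue class modulo 4 lies outside $P$. Put $b_l=f_l(z)$ and $e_l=h_l(z)$ for $l$ in that class, and $b_l=e_l=0$ otherwise.

We call these elements *blocks of $z$*. The $e_l$ are pairwise orthogonal and lie in $P$ by (F3). Moreover,
$$e_lb_l=b_l,\qquad c:=\sum_lt_lb_l\notin P.\tag{2.1}$$

## 3. A local centre modulo the continuity ideal

In this section $\theta$ is discontinuous and $P$ is its continuity ideal.

**Lemma 3.1.** Let $x_l\in A$ $(l\ge1)$ satisfy $\|x_l\|\le t_l$ and $x_lx_n^*=0$ for $l\ne n$. If $x=\sum_lx_l\in P$, then $\sum_lx_l^*x_l\in P$.

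The ranges of the $x_l$ need not be orthogonal. We will reweight $x$ so that the off-diagonal terms are absorbed into a Sylvester equation.

*Proof.* **Step 1: the Sylvester equation.** We have
$$y\in\overline P,\quad D\in A,\quad D+Dy+y^*D\in P\quad\Longrightarrow\quad D\in P.\tag{3.1}$$
Indeed, by (F5), the operator $Z\mapsto Z\rho(y)+\rho(y^*)Z$ on $\mathcal B(S)$ is a sum of two commuting quasinilpotent operators. So $-1$ is not an eigenvalue, and $\rho(D)=0$.

**Step 2: cut-off functions.** The elements $a_l=|x_l|$ are pairwise orthogonal. Put $a=\sum_la_l$. We must show that $a\in P$.

Let $\varphi(t)=(\log(1/t))^{1/4}$ for $0<t<1$. Then $\varphi\ge l$ on the nonzero spectrum of $a_l$. For an open interval $I\subset(0,1)$, put
$$\Omega_I=\{t\in(0,1):\varphi(t)\in I+\mathbb Z\}.$$
Let $s_I$ be the result of applying the function $\operatorname{dist}(\,\cdot\,,\mathbb R\setminus\Omega_I)$ to $a$. Disjoint intervals give orthogonal elements. By Lemma 2.1(2), we can fix $I=(\alpha,\beta)$ with
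$$\overline{s_IA}\subset P.$$

Fix $\gamma\in I$. For $j\ge1$ choose a continuous $g_j:[0,1]\to[0,1]$ that equals 1 where $j-1+\beta\le\varphi\le j+\alpha$, and vanishes except where $j-1+\gamma<\varphi<j+\gamma$. The $g_j$ have pairwise zero products, and take only the values 0 and 1 outside $\Omega_I$.

**Step 3: reweighting.** Label the pairs $(j,l)$ with $1\le l\le j$ by the distinct integers $i=j^2+l$. Put
$$w_i=\exp(-2i^2),\qquad q_i=g_j(a_l),\qquad r_i=\big(g_j(t)/t\big)(a_l),\qquad v_i=xr_i=x_lr_i.$$
Then $v_i\in P$ and $v_i^*v_i=q_i^2$. Also $q_nr_i=0$ for $n\ne i$.

Since $\|r_i\|\le\exp((j+1)^4)$ and $w_i\le\exp(-2j^4)$, the series $\sum w_ir_i$ converges absolutely. Hence
$$v:=\sum_iw_iv_i=x\sum_iw_ir_i\in P.$$
Define
$$D=\sum_iw_i^2q_i^2,\qquad W=\sum_{i<n}w_iw_nv_i^*v_n,\qquad y=\sum_{i<n}\frac{w_n}{w_i}v_i^*v_n.$$
The last series converges absolutely because $w_n/w_i\le e^{-2n}$ for $i<n$. Thus $y\in\overline P$. We have $v^*v=D+W+W^*$ and
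$$W-Dy=\sum_{i<n}w_iw_n(1-q_i^2)r_i\,x^*v_n.$$
Each $(1-q_i^2)r_i$ is a function of some $a_l$ that vanishes outside $\Omega_I$, so it lies in $\overline{s_IA}$. Therefore $W-Dy\in\overline{s_IA}\subset P$. It follows that $D+Dy+y^*D\equiv v^*v\equiv0$. By (3.1), $D\in P$.

**Step 4: recovering $a$.** Let $t\notin\Omega_I$ be a nonzero point of the spectrum of $a_l$. Then $g_j(t)=1$ for some $j\ge l$, and $\varphi(t)\ge\max(1,j-1)\ge j/2$. For $i=j^2+l\le2j^2$ this gives
$$t^{256}\le\exp(-16j^4)\le w_i^2.$$
So in the commutative C\*-algebra generated by the $a_l$, the element $(a^{256}-D)_+$ vanishes wherever $s_I$ does. It therefore lies in $\overline{s_IA}\subset P$. Since $a^{256}\le D+(a^{256}-D)_+$, we obtain $a\in P$. ∎

**Theorem 3.2.** There is a positive $k\in\overline P\setminus P$ such that $H=\operatorname{her}(k)$ has the following properties.

1. For every self-adjoint $y\in H$, either $y_+\in P$ or $y_-\in P$.
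2. $kx\equiv xk$ for every $x\in H$.

*Proof.* **Step 1: a hereditary subalgebra without zero divisors modulo $P$.** There is a hereditary C\*-subalgebra $H_0\subset\overline P$, not contained in $P$, such that
$$\text{of any two orthogonal positive elements of }H_0,\text{ one lies in }P.\tag{3.2}$$
Otherwise, start with $\overline P\ne P$, choose two orthogonal positive elements outside $P$, keep the first, and repeat in the hereditary subalgebra generated by the second. The resulting sequence contradicts Lemma 2.1(2).

We claim that
$$x,y\in H_0,\quad xy\in P\quad\Longrightarrow\quad x\in P\ \text{ or }\ y\in P.\tag{3.3}$$
Put $a=x^*x$ and $b=yy^*$, so that $ab,ba\in P$. By (3.2) and symmetry, we may assume $p=(a^2-b^2)_+\in P$. Then $a^4\le ab^2a+apa\in P$, so $a\in P$. This proves (3.3).

Choose a positive $z\in H_0\setminus P$ with $\|z\|\le t_1$, and take its blocks as in (2.1). Put
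$$k=\sum_lt_le_l,\qquad H=\operatorname{her}(k)\subset H_0.$$
Since $k\ge c$, we have $k\notin P$. Property (1) follows from (3.2).

Let $p_l\in A^{**}$ be the support projection of $e_l$. The $p_l$ are pairwise orthogonal. They are multipliers of $H$, because $p_lk=t_le_l\in H$. Hence $m=\sum_lt_lp_l$ is also a multiplier of $H$.

**Step 2: if $Y\in H$ and $p_lYp_l=0$ for all $l$, then $Y\in P$.** We may assume that $Y$ is a self-adjoint contraction and, after changing its sign, that $Y_-\in P$.

The elements $x_l=t_lY_-^{1/2}p_l\in H$ satisfy $x_lx_n^*=0$ for $l\neq n$. Their sum $x$ satisfies $xx^*\le Y_-$, so $x\in P$. By Lemma 3.1 and the assumption on $Y$,
$$E:=\sum_lt_l^2p_lY_+p_l=\sum_lt_l^2p_lY_-p_l\in P.$$
Put $z_l=t_lY_+^{1/2}p_l$. The Cauchy–Schwarz inequality gives
$$m^2Y_+m^2=\Big(\sum_l t_lz_l\Big)^*\Big(\sum_l t_lz_l\Big)\le\Big(\sum_l t_l^2\Big)E.$$
So $m^2Y_+m^2\in P$. Multiplying on both sides by $\sum_lt_le_l^3$ gives $k^3Y_+k^3\in P$. By (3.3), $Y_+\in P$, and hence $Y\in P$.

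**Step 3: centrality.** Let $x\in H$. Step 2 gives $mx-xm\in P$. Since $b_l(p_l-e_l)=0$, we have $c(m-k)=0$. Thus $u=(m-k)x\in H$ satisfies $cuu^*=0$. As $c\notin P$, (3.2) gives $u\in P$. Applying this to $x^*$ and taking adjoints gives $x(m-k)\in P$. Therefore
$$kx\equiv mx\equiv xm\equiv xk.\qquad∎$$

In particular,
$$k^2xk\equiv kxk^2\qquad(x\in A).\tag{3.4}$$

## 4. Proofs of Theorems A and B

### Proof of Theorem A

Let $\theta:A\to B$ have dense range. It suffices to prove continuity when $B$ is primitive. For general $B$ this shows that $S$ lies in every primitive ideal, so $S\subset\operatorname{rad}B$.

Let $E$ be a faithful simple $B$-module, and suppose that $S\ne0$. Then $SE$ spans $E$, so $\theta(a)S=0$ implies $\theta(a)=0$. Thus $P=\ker\theta$.

Take $k$ from Theorem 3.2 and put $\kappa=\theta(k)$. Then $\kappa^2\ne0$, and $\kappa$ is quasinilpotent by (F5). By (3.4) and density,
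$$\kappa^2b\kappa=\kappa b\kappa^2\qquad(b\in B).$$
Choose $\xi\in E$ with $\kappa^2\xi\ne0$. Since $\kappa$ has no nonzero eigenvalue, $\kappa\xi$ and $\kappa^2\xi$ are linearly independent. Jacobson's density theorem for Banach algebras gives $b\in B$ with $b\kappa\xi=0$ and $b\kappa^2\xi=\xi$. The displayed identity then gives $0=\kappa\xi$, a contradiction. ∎

### Proof of Theorem B

As in Esterle's commutative theorem [E2], we show that a total order is incompatible with completeness.

Suppose that $\theta:A\to B$ is surjective and discontinuous. The ideal $\theta(P)=\{b:bS=0\}$ is closed, and $P\supset\ker\theta$. So $C=B/\theta(P)$ is a Banach algebra, and the induced surjection $q:A\to C$ has kernel $P$.

Take $k$ and $H$ from Theorem 3.2, and put $\kappa=q(k)$. This element is quasinilpotent but not nilpotent. Consequently,
$$\text{there is no }M\text{ with }\|\kappa^j\|\le M\|\kappa^{j+1}\|\text{ for all large }j.\tag{4.1}$$

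**Step 1: comparison modulo $P$.** For positive $a,b\in H$, write $a\preceq b$ if $a\le b+p$ for some positive $p\in H\cap P$. Any two positive elements are comparable, by Theorem 3.2(1). Applying (F2) and (F1) in $H$ gives
$$a\preceq b\quad\Longrightarrow\quad a\equiv wb^{1/2}w^*\ \text{ for some }w\in H.\tag{4.2}$$
Also, for integers $r\ge1$,
$$k^{2r}\preceq a\quad\Longrightarrow\quad k^{4r}\preceq a^2.\tag{4.3}$$
Indeed, if $d=a+p-k^{2r}\ge0$, then Theorem 3.2(2) gives $a^2\equiv k^{4r}+2k^rdk^r+d^2$.

**Step 2: a dichotomy.** For each $\xi\in C$ there is $n\in\mathbb N$ such that one of the following holds:
$$\|\kappa\xi\kappa^{j+1}\|\le n\|\kappa^{j+4}\|\qquad\text{for all }j\ge0,\tag{4.4}$$
$$\|\kappa^{j+64}\|\le n\|\kappa\xi\kappa^{j+1}\|\qquad\text{for all }j\ge0.\tag{4.5}$$
To see this, write $\xi=q(x)$ and put $y=kxk\in H$. Then $q(yk^j)=\kappa\xi\kappa^{j+1}$.

Suppose first that $|y|^{1/2}\preceq k^8$. By (F1), $y=y_0|y|^{1/2}$ with $y_0\in H$. By (4.2), $y\equiv y_0wk^4w^*$ with $w\in H$. Thus $yk^j\equiv y_0ww^*k^{j+4}$, which gives (4.4).

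Otherwise $k^8\preceq|y|^{1/2}$. Three applications of (4.3) give $k^{64}\preceq|y|^4$. By (4.2), $k^{64}\equiv wy^*yw^*$ with $w\in H$. Thus $k^{j+64}\equiv wy^*(yk^j)w^*$, which gives (4.5).

**Step 3: Baire's theorem.** Let $S'$ be the separating space of $q$. It contains $q(\overline P)$: if $p_n\to a$ with $p_n\in P$, then $a-p_n\to0$ and $q(a-p_n)=q(a)$.

By Lemma 2.1(1) applied to $q$, the Banach space $X=\overline{q(k^t)S'}$ is independent of $t>0$. Taking $t=1/2$ shows that $\kappa\in X$. Taking $t=64$ shows that $\kappa^{64}S'$ is dense in $X$.

For each $n$, conditions (4.4) and (4.5) define closed subsets of $X$. These countably many sets cover $X$, so one of them has nonempty interior.

If it is defined by (4.4), it is absolutely convex and therefore contains a nonzero multiple of $\kappa$. This gives $\|\kappa^{j+3}\|\le M\|\kappa^{j+4}\|$ for all $j$, contrary to (4.1).

If it is defined by (4.5), it contains some $\xi=\kappa^{64}\xi_0$. By (3.4), $\kappa\xi\kappa^{j+1}=\kappa\xi_0\kappa^{j+65}$. This gives $\|\kappa^{j+64}\|\le M\|\kappa^{j+65}\|$ for all $j$, again contrary to (4.1). ∎

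## 5. Theorem C: condition (c) implies (a) and (b)

Let $P$ be any root ideal. Let $k\in\overline P\setminus P$ be positive and commute with $\operatorname{her}(k)$ modulo $P$. Scale it so that $\|k\|\le t_1$, and let $b_l,e_l$ be blocks of $k$. For sequences $u,v$ in $A$ with $\|u_l\|,\|v_l\|=O(l)$, put
$$T(u)=\sum_lt_l^2u_lb_l,\qquad\langle u,v\rangle=\sum_lt_l^4b_lu_l^*v_lb_l.$$

**Lemma 5.1.**

1. $T(u)^*T(v)\equiv\langle u,v\rangle$.
2. If $A$ satisfies (c), there are contractions $u^{(1)},u^{(2)},\dots\in\ell^\infty(A)$ with $T(u^{(n)})\notin P$ and $u^{(n)*}u^{(m)}=0$ for $n\ne m$.

*Proof.* (1) For $l<n$ in the chosen residue class, put
$$Y_{ln}=t_l^2t_n^2\sum_{r\ge0}(k^{-r-1}b_l)\,u_l^*v_n\,(b_nk^r)\in\operatorname{her}(k),$$
where $k^{-r-1}b_l$ is defined by functional calculus. We have $\|k^{-r-1}b_l\|\le t_{l+2}^{-r-1}$. Since $n\ge l+4$, we also have $\|b_nk^r\|\le(t_{l+2}/2)^r$ and $t_n\le t_{l+2}$. Thus
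$$\|Y_{ln}\|\le2t_l^2t_n\|u_l\|\|v_n\|,$$
and $Y=\sum_{l<n}Y_{ln}$ converges in $\operatorname{her}(k)$. Telescoping gives
$$\sum_{l<n}t_l^2t_n^2b_lu_l^*v_nb_n=kY-Yk\in P.$$
For the terms with $l>n$, interchange $u$ and $v$ and take adjoints.

(2) Put
$$\mathcal I=\{y\in\ell^\infty(A):T(yu)\in P\text{ for all }u\in\ell^\infty(A)\}.$$
This is a right ideal. By (1), $T(u)\in P$ if and only if $\langle u,u\rangle\in P$. Since $\langle vu,vu\rangle\le\|v\|^2\langle u,u\rangle$, it is also a left ideal. It contains the constant sequences with value in $P$.

The sequence $b=(b_l)$ is not in $\mathcal I$, because $T(b)=c^2\notin P$. By (F3), $e=(e_l)$ is not in $\overline{\mathcal I}$.

Suppose that $\overline{\mathcal I}$ has finite codimension. Then some finite-dimensional irreducible representation $\pi$ vanishes on $\mathcal I$ but not at $e$. By (c), $\pi(x)=\lim_{\mathcal U}\sigma(x_l)$. Evaluating on constant sequences gives $\sigma(P)=0$. Since each $e_l$ lies in $P$, we get $\pi(e)=0$, a contradiction.

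So by (F4) there are pairwise orthogonal positive elements $y^{(n)}\notin\mathcal I$. Choose contractions $u^{(n)}\in y^{(n)}\ell^\infty(A)$ with $T(u^{(n)})\notin P$. ∎

**Proof of (c)$\Rightarrow$(a).** Suppose that $\theta$ is discontinuous. By Theorem 3.2, Lemma 5.1 applies to its continuity ideal $P=\ker\rho$. Put $\eta_n=T(u^{(n)})$ and $d_n=\langle u^{(n)},u^{(n)}\rangle$. Neither $\eta_n^*$ nor $d_n$ lies in $P$. Choose $M_n>0$ with
$$M_n\|\rho(d_n)\|\ge n\|\rho(\eta_n^*)\|.$$
Choose integers $l_1<l_2<\cdots$ with $l_n\ge M_1+\dots+M_n$, and put
$$v_l=\sum_{n:\ l_n\le l}M_nu_l^{(n)}.$$
Then $\|v_l\|\le l$. By orthogonality, and because each $b_l$ lies in $P$,
$$\eta_n^*T(v)\equiv\langle u^{(n)},v\rangle\equiv M_nd_n.$$
Applying $\rho$ gives $\|\rho(T(v))\|\ge n$ for every $n$, which is impossible. ∎

**Proof of (c)$\Rightarrow$(b).** Assume (c), and let $A/I$ be infinite-dimensional and satisfy a polynomial identity.

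*Case 1: $I$ is closed.* By Kaplansky's theorem [Ro], the irreducible representations of $A/I$ have bounded finite dimension. So $A$ has pairwise inequivalent irreducible representations $\sigma_1,\sigma_2,\dots$ of one dimension. For a free ultrafilter $\mathcal U$, the representation $\pi(x)=\lim_{\mathcal U}\sigma_l(x_l)$ is irreducible.

By (c), $\pi$ vanishes on $\ell^\infty(J)$ for some closed ideal $J$ of finite codimension. But only finitely many $\sigma_l$ vanish on $J$. For every other $l$ there is a contraction $x_l\in J$ with $\sigma_l(x_l)=1$. This is a contradiction.

*Case 2: $I$ is not closed.* Choose a positive $a\in\overline I\setminus I$ with $\|a\|<1$. Put $b=f(a)$, where $f(t)=1/\log(1/t)$ and $f(0)=0$. Then $a\in b^mA$ for every $m$, so $I$ contains no power of $b$. Let $P\supset I$ be maximal among the ideals containing no power of $b$. Then $P$ is prime, and $b\in\overline P\setminus P$.

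We use two known theorems.

- Every semiprime ideal of a C\*-algebra is a root ideal (Gardella, Kitamura and Thiel [GKT]).
- A prime algebra satisfying a polynomial identity embeds in $M_d(F)$ for some field $F$, and each of its nonzero ideals contains a nonzero central element (Posner and Rowen; see [Ro]).

Thus some $z\in\overline P\setminus P$ is central modulo $P$, and Lemma 5.1 applies with $k=z^*z$. The elements $T(u^{(n)})T(u^{(n)})^*$ are not nilpotent modulo $P$, and their pairwise products lie in $P$. However,
$$M_d(F)\text{ contains at most }d\text{ non-nilpotent matrices with pairwise zero products},\tag{5.1}$$
because the ranges of their $d$-th powers are nonzero and linearly independent. This is a contradiction. ∎

## 6. Theorem C: the converse implications

**Proposition 6.1.** Suppose that $\ell^\infty(A)$ has a nonstandard irreducible representation $\pi$ of finite dimension $n$. Then there are a unital commutative algebra $V$, which is an integral domain with a character, and a homomorphism $\Phi:A\to M_n(V)$ with infinite-dimensional range and non-closed kernel.

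*Proof.* The closed ideal $J=\{a:\pi(a,a,\dots)=0\}$ has finite codimension. Every irreducible representation that factors through $\ell^\infty(A/J)=\ell^\infty\otimes(A/J)$ is standard. So there is a positive contraction $e=(e_l)\in\ell^\infty(J)$ with $\varepsilon:=\|\pi(e)\|/2>0$.

**Step 1: approximating $\pi$.** We claim that $\pi$ is a pointwise limit of maps $x\mapsto\phi(x_l)$, where $l\in\mathbb N$ and $\phi:A\to M_n$ is positive and linear with $\|\phi\|\le n$.

The states $x\mapsto\psi(x_l)$, with $l\in\mathbb N$ and $\psi$ a state of $A$, determine positivity in $\ell^\infty(A)$. Their weak\* closure therefore contains every pure state [Di, 3.4.1], including $\pi(\cdot)_{11}$. Choose contractions $s_i\in\ell^\infty(A)$ such that $\pi(s_i)$ is the $(i,1)$ matrix unit. Then $\pi(x)_{ij}=\pi(s_i^*xs_j)_{11}$. So the maps $\phi(a)=[\psi(s_{i,l}^*as_{j,l})]_{i,j}$ prove the claim.

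**Step 2: making the approximation uniform.** We choose indices $l_1,l_2,\dots$ recursively so that the following holds. For every set $F$ of $N$ contractions in $A$, there is a positive linear map $\phi_F:A\to M_n$ of norm at most $n$ with
$$\|\phi_F(ab)-\phi_F(a)\phi_F(b)\|\le2^{-N^2}\qquad(a,b\in F),\tag{6.1}$$
$$\|\phi_F(e_{l_N})\|\ge\varepsilon,\qquad\|\phi_F(e_{l_j})\|\le2^{-N}\quad(j<N).\tag{6.2}$$

Suppose that no index can serve as $l_N$. For each $l$, choose an $N$-element set on which $l$ fails. These sets form $N$ elements of $\ell^\infty(A)$. Apply Step 1 to these elements, their pairwise products, $e$, and the constant sequences with values $e_{l_j}$ $(j<N)$. Since $\pi$ is multiplicative and annihilates those constant sequences, we obtain an $l$ and a map satisfying (6.1) and (6.2) for the set chosen at $l$. This is a contradiction.

Put $h=\sum_N2^{-N}e_{l_N}$. Positivity and (6.2) give
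$$\varepsilon2^{-|F|}\le\|\phi_F(h)\|\le(2n+1)2^{-|F|}.\tag{6.3}$$

**Step 3: the algebra $V$.** Let $\mathcal F$ be the set of nonempty finite subsets of the unit ball of $A$. Let $\mathcal V$ be an ultrafilter on $\mathcal F$ containing every set $\{F:F\supset F_0\}$. Put
$$\mathfrak q=\{f\in\ell^\infty(\mathcal F):\text{ for each }m\in\mathbb N,\ |f(F)|\le2^{-m|F|}\text{ for }\mathcal V\text{-almost all }F\}.$$
This is an ideal, because $|F|\to\infty$ along $\mathcal V$. It is prime: if $f,g\notin\mathfrak q$, then $|fg|>2^{-(m+m')|F|}$ almost everywhere for some $m,m'$. It lies in the kernel of $\lim_{\mathcal V}$. So $V=\ell^\infty(\mathcal F)/\mathfrak q$ is an integral domain with a character.

Let $\Phi(a)\in M_n(V)$ be the class of $(\phi_F(a))_F$. By (6.1), $\Phi$ is a homomorphism.

Let $r$ be a nonzero polynomial vanishing to order $m\ge1$ at 0. The norm of the positive matrix $\phi_F(h)$ is an eigenvalue. So (6.3) gives a constant $c_r>0$ with $\|r(\phi_F(h))\|\ge c_r2^{-m|F|}$ for large $|F|$. Hence $r(\Phi(h))\ne0$, and $\Phi(A)$ is infinite-dimensional.

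If $\ker\Phi$ were closed, (F4) would contradict (5.1) over the fraction field of $V$. ∎

Since $M_n(V)$ satisfies a polynomial identity, this proves (b)$\Rightarrow$(c). For the last implication we use the following result.

**Esterle's theorem** ([E1]; see [Da, §5.7]). *Under CH, every non-unital commutative complex algebra that is an integral domain of cardinality $2^{\aleph_0}$ embeds in a commutative radical Banach algebra.*

Assume CH and $|A|\le2^{\aleph_0}$, and suppose that (c) fails. Let $V_0\subset V$ be the unital algebra generated by the matrix entries of $\Phi(A)$. It has cardinality $2^{\aleph_0}$.

Apply Esterle's theorem to the kernel of the character on $V_0$. This embeds $V_0$ in the unitization $R^\#$ of a commutative radical Banach algebra $R$. Applying the embedding entrywise gives a homomorphism $A\to M_n(R^\#)$ with the same kernel as $\Phi$. That kernel is not closed, so (a) fails. This completes the proof of Theorem C. ∎

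## 7. Proof of Theorem D

**The algebra.** Put $d_j=j2^j$ and $r_j=2^j-1$, and let
$$X_k=\prod_{j=1}^k\big(\mathbb{CP}^{d_j}\times\mathbb{CP}^{d_j}\big).$$
Let $L_j,K_j$ be the pullbacks of the tautological line bundles of the $j$-th pair of factors. The bundle
$$E_k=\bigoplus_{j=1}^k\big(L_j\oplus K_j^{\oplus r_{j-1}}\big)$$
over $X_k$ has rank $r_k$. Suppressing pullbacks,
$$E_{k+1}=E_k\oplus(\mathbb C^{r_k}\otimes K_{k+1})\oplus L_{k+1}.$$
Let $A_k$ be the C\*-algebra of continuous sections of $\operatorname{End}E_k$, and denote its unit by $1_k$.

Choose a sequence $(\omega_k)$ in the infinite product of all the factors, such that every tail of the sequence is dense. Identify the fibre of $E_k$ at the image of $\omega_k$ unitarily with $\mathbb C^{r_k}$. Embed $A_k$ in $A_{k+1}$ by
$$a\mapsto a\oplus\big(a(\omega_k)\otimes1\big)\oplus0.$$
Let $A$ be the inductive limit. It is an infinite-dimensional separable AH algebra.

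If $0\ne a\in A_j$, then $a(\omega_k)\ne0$ for some $k\ge j$. The image of $a$ in each $A_m$ with $m>k$ vanishes nowhere, so it is full there. Since every nonzero closed ideal of $A$ meets some $A_j$ nontrivially, $A$ is simple. In particular it has no nonzero finite-dimensional representation.

**The obstruction.** Fix $k>N\ge1$, and put $s_j=c_1(L_j)$ and $u_j=c_1(K_j)$. The Euler class of $\operatorname{Hom}(L_N,E_k\ominus L_N)^{\oplus N}$ is
$$\prod_{j\le k,\ j\ne N}(s_j-s_N)^N\ \prod_{j\le k}(u_j-s_N)^{Nr_{j-1}}$$
in the ring $H^*(X_k)=\mathbb Z[s_j,u_j:j\le k]/(s_j^{d_j+1},u_j^{d_j+1}:j\le k)$. The monomial
$$s_N^{N(r_N-1)}\prod_{N<j\le k}s_j^Nu_j^{Nr_{j-1}}$$
occurs with coefficient $\pm1$, and is nonzero by the choice of $d_j$. So the Euler class is nonzero. Hence any $N$ sections of $\operatorname{Hom}(L_N,E_k\ominus L_N)$ have a common zero.

Apply this to the corresponding corners of $N$ self-adjoint elements of $A_k$. At a common zero, a unit vector in $L_N$ is an eigenvector of all of them. It is also fixed by the image of $1_N$. Extending its vector state to $A$ and approximating, we obtain:

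> For any $N$ self-adjoint contractions $a_1,\dots,a_N\in A$, there is a state $\psi$ of $A$ with $\psi(1_N)=1$ and $\psi(a_i^2)-\psi(a_i)^2\le1/N$ for all $i$.

**A character on $\ell^\infty(A)$.** Given a set $F$ of $N$ self-adjoint contractions in $\ell^\infty(A)$, apply this statement to their $N$-th coordinates, and put $\chi_F(x)=\psi(x_N)$. Let $\chi$ be a weak\* cluster point of the net $(\chi_F)$.

Then $\chi((1_l)_l)=1$, so $\chi$ is a state. Moreover $\chi(x^2)=\chi(x)^2$ for every self-adjoint $x$, so $\chi$ is a character. It is nonstandard because $A$ has no character.

Proposition 6.1, applied to $\tilde A$ with $n=1$, now gives a nonzero homomorphism from $A$ into the commutative algebra $V$. Since $A$ has no character, its range lies in the kernel of the character of $V$. Under CH, Esterle's theorem embeds this range in a commutative radical Banach algebra. The resulting homomorphism has a nonzero proper kernel. As $A$ is simple, that kernel is not closed, so the homomorphism is discontinuous. ∎

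The unitization $\tilde A$ is a unital counterexample with exactly one finite-dimensional irreducible representation.

## 8. Proof of Corollary E

We verify (c). Let $\pi$ be an irreducible representation of $\ell^\infty(A)$ of finite dimension $n$. Let $J$ be the intersection of the kernels of all representations of $A$ of dimension at most $n$. By hypothesis, $J$ has finite codimension. Every irreducible representation of $J$ has dimension greater than $n$. As in Section 6, it suffices to show that $\pi$ vanishes on $\ell^\infty(J)$.

Call a finite-dimensional C\*-algebra *large* if all its matrix summands have size greater than $n$. A nonzero large algebra contains a copy of $M_{n+1}$ whose unit $q$ satisfies $1-q\precsim q$. The same then holds for a product of such algebras. So a product of large algebras has no nonzero representation of dimension at most $n$.

Fix a positive contraction $x=(x_l)\in\ell^\infty(J)$ and $\varepsilon>0$.

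*Real rank zero.* Let $\sigma$ be an irreducible representation of $J$. Glimm's lemma gives $n+1$ orthogonal equivalent positive elements outside $\ker\sigma$. By real rank zero they can be replaced by projections. So the copies of $M_{n+1}$ in $J$ generate it as a closed ideal.

For each $l$, choose finitely many such copies, with units $q_i$, generating a closed ideal $I$ with $\operatorname{dist}(x_l,I)<\varepsilon/3$. Since $I$ has an approximate unit of projections, there is a projection $r_l\in I$ with $\|x_l-r_lx_lr_l\|<\varepsilon$ and $q_i\precsim r_l$ for all $i$. Every irreducible representation of $r_lIr_l$ then has dimension greater than $n$.

A unital real rank zero algebra with this property contains a unital large subalgebra [PR, Proposition 5.7]. Hence $\pi((r_l)_l)=0$, and $\|\pi(x)\|\le\varepsilon$.

*Finite nuclear dimension.* The ideal $J$ is separable and has finite nuclear dimension $m$. Because its irreducible representations have dimension greater than $n$, its $m$-decomposable approximations can be chosen to factor through large algebras [WZ, §3]. So there are large algebras $F_l^{(j)}$ and completely positive contractive order zero maps $\phi_l^{(j)}:F_l^{(j)}\to J$ with
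$$x_l\le\varepsilon+\sum_{j=0}^m\phi_l^{(j)}(1).$$
For each $j$, the map $\pi\circ\prod_l\phi_l^{(j)}$ has order zero. Its supporting \*-homomorphism [WZ, Theorem 1.2] is a representation of $\prod_lF_l^{(j)}$ of dimension at most $n$, so the map is zero. Again $\|\pi(x)\|\le\varepsilon$.

In both cases $\pi(x)=0$, since $\varepsilon$ was arbitrary. ∎

## References

- [AAK] S. Albeverio, Sh. A. Ayupov, K. K. Kudaybergenov, *Structure of derivations on various algebras of measurable operators for type I von Neumann algebras*, arXiv preprint, August 2008.
- [AD] E. Albrecht, H. G. Dales, *Continuity of homomorphisms from C\*-algebras and other Banach algebras*, in: Radical Banach Algebras and Automatic Continuity, Lecture Notes in Math. 975, Springer, 1983, 375–396.
- [BC] W. G. Bade, P. C. Curtis, *Homomorphisms of commutative Banach algebras*, Amer. J. Math. 82 (1960), 589–608.
- [CR] T. G. Cho, J. C. Rho, *Epimorphisms of noncommutative C\*-algebras*, J. Korean Math. Soc. 23 (1986), 185–190.
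- [Da] H. G. Dales, *Banach Algebras and Automatic Continuity*, Oxford University Press, 2000.
- [Di] J. Dixmier, *C\*-Algebras*, North-Holland, 1977.
- [DW] H. G. Dales, W. H. Woodin, *An Introduction to Independence for Analysts*, Cambridge University Press, 1987.
- [E1] J. Esterle, *Homomorphismes discontinus des algèbres de Banach commutatives séparables*, Studia Math. 66 (1979), 119–141.
- [E2] J. Esterle, *Theorems of Gelfand–Mazur type and continuity of epimorphisms from C(K)*, J. Funct. Anal. 36 (1980).
- [ELN] G. A. Elliott, C. G. Li, Z. Niu, *A simple separable C\*-algebra which is not singly generated*, arXiv:2608.13707.
- [Er] O. Ermert, *Continuity of homomorphisms from AF-C\*-algebras and other inductive limit C\*-algebras*, J. London Math. Soc. (2) 54 (1996).
- [GKT] E. Gardella, K. Kitamura, H. Thiel, *Semiprime ideals in C\*-algebras*, arXiv:2311.17480.
- [GT] E. Gardella, H. Thiel, *Rings and C\*-algebras generated by commutators*, arXiv:2301.05958.
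- [Pe] G. K. Pedersen, *C\*-Algebras and Their Automorphism Groups*, Academic Press, 1979.
- [PR] F. Perera, M. Rørdam, *AF-embeddings into C\*-algebras of real rank zero*, J. Funct. Anal. 217 (2004).
- [Ro] L. H. Rowen, *Polynomial Identities in Ring Theory*, Academic Press, 1980.
- [RR] L. Robert, M. Rørdam, *Divisibility properties for C\*-algebras*, Proc. London Math. Soc. 106 (2013); arXiv:1106.5523.
- [Ru] V. Runde, *An epimorphism from a C\*-algebra is continuous on the center of its domain*, J. Reine Angew. Math. 439 (1993).
- [Si] A. M. Sinclair, *Automatic Continuity of Linear Operators*, Cambridge University Press, 1976.
- [Ve] A. R. Villena, *Automatic continuity in associative and nonassociative context*, Irish Math. Soc. Bull. 46 (2001), 43–76.
- [Vi] J. Villadsen, *On the stable rank of simple C\*-algebras*, J. Amer. Math. Soc. 12 (1999).
- [WZ] W. Winter, J. Zacharias, *The nuclear dimension of C\*-algebras*, Adv. Math. 224 (2010); arXiv:0903.4914.
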